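# The Betti numbers of the Milnor fiber of a hyperplane arrangement are not combinatorial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two arrangements of 16 hyperplanes in $\mathbb C^6$, defined over $\mathbb Q$, that have isomorphic intersection lattices but whose Milnor fibers have different Betti numbers. This answers a problem of Falk and Randell in the negative. More generally, the lattice fails to determine the $q$-th Betti number for every $q\ge3$, and it fails to determine the multiplicities of every monodromy eigenvalue other than $1$. Hence the cohomology of rank one local systems and the characteristic varieties are not combinatorial. We also show that the torsion in the homology of the Milnor fiber is not combinatorial, answering a question of Denham and Suciu.

## 1. Introduction

Let $\mathcal A$ be a central arrangement of $N$ hyperplanes in $\mathbb C^r$ with reduced defining polynomial $Q$. Let $M=M(\mathcal A)\subset\mathbb P^{r-1}$ be its projective complement and $F=F(\mathcal A)=Q^{-1}(1)$ its Milnor fiber. An invariant is *combinatorial* if it depends only on the intersection lattice.

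Orlik and Solomon [OS] proved that the algebra $H^*(M)$ is combinatorial. Much of the subject asks how far this correspondence between lattice and topology extends. One instance is the comparison of supersolvability with the Koszul property, carried out for root ideal arrangements by Hultman [Hu] and settled in general in [LLM]. Another concerns the Milnor fiber. The algebra $H^*(M)$ is the part of $H^*(F)$ on which the monodromy has eigenvalue $1$, and one wants to know whether the rest is combinatorial too. Falk and Randell [FR, Problem 4.5] posed this as follows:

> Prove that the homology of the Milnor fiber of $\mathcal A$ depends only on the underlying matroid.

### Previous results

On the positive side, the Milnor fibration is constant in connected families with constant lattice [Ra]. The cohomology of a rank one local system is combinatorial under a nonresonance condition [ESV]. The Hodge spectrum is combinatorial [BS]. So is $b_1(F)$ for line arrangements with only double and triple points [PS2].

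On the negative side, neither $\pi_1(M)$ [Ry] nor the Bernstein–Sato polynomial [W] is combinatorial. The linking invariant of [AFG] distinguishes further pairs of line arrangements, including rational ones [GV]. However, [GV] reports that twisted cohomology and Milnor fiber Betti numbers do not distinguish its pairs. For *topological* line arrangements, which need not be algebraic, the first Betti number can vary [Su].

For complex arrangements, the questions about Milnor fibers, local systems and torsion [DS, Question 1.2] are treated as open in the recent papers [X1, X2, Su].

### Results

For $\varepsilon=\pm1$ let $P_\varepsilon=\prod_{i=1}^{10}\ell_i$, where $\ell_i=a_ix_1+a_i'x_2+x_3$ has the following coefficients.

| $i$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|
| $a_i$ | 4 | 16 | −2 | 16 | −1 | −2 | −1 | $8\varepsilon$ | $8\varepsilon$ | 4 |
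| $a_i'$ | 4 | 16 | 16 | −2 | 8 | 8 | 4 | $-\varepsilon$ | −2 | $-\varepsilon$ |

Up to rescaling coordinates, these lines come from a Zariski pair of Guerville-Ballé and Viu-Sos [GV].

**Theorem A.** *The two arrangements $\mathcal A_\pm$ in $\mathbb C^6$ defined by*
$$P_{\pm}(x_1,x_2,x_3)\prod_{j=1}^3y_j(x_j-y_j)$$
*have isomorphic intersection lattices. The Betti numbers $b_0,\dots,b_5$ of their Milnor fibers are*
$$F(\mathcal A_+):\quad 1,\ 15,\ 105,\ 356,\ 568,\ 943,$$
$$F(\mathcal A_-):\quad 1,\ 15,\ 105,\ 356,\ 567,\ 942.$$
*The monodromy has the eigenvalue $-1$ on $H^4(F(\mathcal A_+);\mathbb C)$ and is trivial on $H^4(F(\mathcal A_-);\mathbb C)$.*

**Theorem B.** *For every $q\geq3$ there are two arrangements over $\mathbb Q$ with isomorphic lattices whose Milnor fibers have different $q$-th Betti numbers. For $q=3$ one can take 18 hyperplanes in $\mathbb C^5$.*

**Theorem C.** *For every root of unity $\lambda\ne1$ there are two arrangements with isomorphic lattices, and a degree $q$, such that $\lambda$ is an eigenvalue of the monodromy on $H^q(F;\mathbb C)$ for exactly one of them.*

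**Theorem D.** *For every prime $p$ there are two arrangements with isomorphic lattices, and a degree $q$, such that $H_q(F;\mathbb Z)$ has $p$-torsion for exactly one of them.*

In the pair with 18 hyperplanes, the local system with all monodromies $-1$ has $H^3\ne0$ for exactly one member. This local system is invariant under every relabeling of the hyperplanes. So **twisted Betti numbers and characteristic varieties are not combinatorial**.

We do not settle the cases $q=1,2$. In particular, the question for line arrangements remains open.

The main idea is Proposition 3.2. Replacing a hyperplane by several hyperplanes "in series" turns the cohomology of a complement *relative* to that hyperplane into the absolute cohomology of a larger complement. Cohomology relative to a triangle of lines detects the holonomy of a local system around the triangle. That holonomy is essentially the linking invariant of [AFG], which is not combinatorial.

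## 2. Preliminaries

Coefficients lie in an algebraically closed field $\Bbbk$, which is $\mathbb C$ unless stated otherwise. A rank one local system on $M$ is determined by its monodromies around the hyperplanes, whose product is $1$. For $\lambda^N=1$, let $\mathcal L_\lambda$ be the system with all monodromies equal to $\lambda$. The map $F\to M$ is a cyclic cover of degree $N$. If $\operatorname{char}\Bbbk\nmid N$, the eigenspace decomposition of the monodromy is therefore
$$H^q(F;\Bbbk)=\bigoplus_{\lambda^N=1}H^q(M;\mathcal L_\lambda).\tag{1}$$

Put $\Pi_\lambda(\mathcal A)=\sum_q\dim H^q(M;\mathcal L_\lambda)\,t^q$, and put $\Pi_\lambda(\mathcal A)=0$ if $\lambda^N\ne1$. The complement of $\mathcal A$ in $\mathbb C^r$ is $M\times\mathbb C^*$, and its twisted Poincaré polynomial is $(1+t)\Pi_\lambda(\mathcal A)$. The Künneth formula gives
$$\Pi_\lambda(\mathcal A\times\mathcal A')=(1+t)\,\Pi_\lambda(\mathcal A)\,\Pi_\lambda(\mathcal A').\tag{2}$$
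The polynomial $\Pi_1$ is combinatorial and independent of $\Bbbk$ [OS].

For a form $f$ of even degree, the *sign system of $f$* is the rank one local system on $\{f\neq0\}$ associated with the double cover $w^2=f$.

We use four published results.

**(R1)** [Ha] The complement of $n>r$ hyperplanes in general position in $\mathbb P^r$ is homotopy equivalent to the $r$-skeleton of $(S^1)^{n-1}$. So a nontrivial rank one local system on it, over any field, has cohomology only in degree $r$.

**(R2)** [OkS] If curves $C_1,C_2\subset\mathbb C^2$ of degrees $d_1,d_2$ meet in $d_1d_2$ distinct points, then
$$\pi_1(\mathbb C^2\setminus(C_1\cup C_2))=\pi_1(\mathbb C^2\setminus C_1)\times\pi_1(\mathbb C^2\setminus C_2).$$

**(R3)** [CDO] A nonempty flat of a projective arrangement is *dense* if the hyperplanes containing it form a connected matroid. Let $\mathcal L$ be a complex rank one local system on $M$, and fix a hyperplane $H$ of the arrangement. Suppose that, for every dense flat $X\subseteq H$, the product of the monodromies around the hyperplanes containing $X$ is not $1$. Then $H^q(M;\mathcal L)=0$ for $q\ne\dim M$.

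**(R4)** [PS1, Theorem C] Give the lines of a projective line arrangement integer weights $w_H$, not all divisible by a prime $d$. Let $\lambda\in\mathbb C^*$ have order a power of $d$, with $\lambda^{\sum w_H}=1$. Consider the equations over $\mathbb F_d$
$$\Big(\sum_{H\ni x}w_H\Big)\eta_G=\Big(\sum_{H\ni x}\eta_H\Big)w_G\qquad(x\text{ an intersection point},\ G\ni x).$$
If every solution $\eta$ is a multiple of $w$, then the local system with monodromies $\lambda^{w_H}$ has $H^1=0$.

This is the degree one case of the bound of twisted Betti numbers by Aomoto–Betti numbers modulo $d$. The equations say that $w\wedge\eta=0$ in the Orlik–Solomon algebra. At a double point they read $w_G\eta_H=w_H\eta_G$. At a point where the weights sum to zero in $\mathbb F_d$ without all vanishing, they read $\sum_{H\ni x}\eta_H=0$.

## 3. Series extensions compute relative cohomology

In this section $\Bbbk$ is arbitrary. The following lemma is a form of the standard computation of convolutions of Kummer sheaves; compare [Ka].

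**Lemma 3.1.** *Let $\rho_k:(\mathbb C^*)^k\to\mathbb C$ be the sum of the coordinates, and put $\Delta_k=\rho_k^{-1}(1)$. Let $\mathcal S$ be the rank one local system with monodromy $\lambda\neq1$ in each coordinate.*

1. *$H^*(\Delta_k;\mathcal S)$ is one-dimensional and lies in degree $k-1$.*
2. *$H^*(\rho_k^{-1}(D);\mathcal S)=0$ for every open disc $D$ centered at $0$.*
3. *If $\lambda^k\ne1$, then $H_c^*(\rho_k^{-1}(0);\mathcal S)=0$.*

*Proof.* The space $\Delta_1$ is a point. For $k\geq2$, $\Delta_k$ is the complement of $k+1$ hyperplanes in general position in $\mathbb P^{k-1}$, with Euler characteristic $(-1)^{k-1}$. So part 1 follows from (R1).

Scaling by positive reals shows that $\rho_k^{-1}(D)\hookrightarrow(\mathbb C^*)^k$ is a homotopy equivalence. A nontrivial rank one system on a torus is acyclic, which gives part 2.

Finally, $\rho_k^{-1}(0)$ is either empty or the product of its projectivization with $\mathbb C^*$. The monodromy along this $\mathbb C^*$ is $\lambda^k$, which gives part 3. ∎

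Let $\ell_1,\dots,\ell_n$ be pairwise nonproportional linear forms in $x_1,x_2,x_3$, all of whose coefficients are nonzero. Put $\ell_{n+j}=x_j$ for $j=1,2,3$, and
$$U=\mathbb P^2\setminus\{\ell_1\cdots\ell_n=0\},\qquad H_j=U\cap\{x_j=0\},\qquad Z=H_1\cup H_2\cup H_3.$$
The coordinate points $e_1,e_2,e_3$ lie in $U$, so the punctured triangle $Z$ is connected. Put $U^\circ=U\setminus Z$, and let $\iota:U^\circ\hookrightarrow U$ be the inclusion.

Choose positive integers $k_1,\dots,k_{n+3}$ with $k_1=1$. Put $N=\sum k_i$ and $\kappa=\sum(k_i-1)$. The *series extension* is the arrangement of the $N$ hyperplanes $y_{ir}=0$ in the $(3+\kappa)$-dimensional space
$$\{(x,y):\ y_{i1}+\dots+y_{ik_i}=\ell_i(x)\ \text{ for }1\le i\le n+3\}.$$

Its lattice is determined by the $k_i$ and the lattice of the $n+3$ lines. Indeed, flats correspond to the sets of hyperplanes passing through a point. For fixed $x$, the possible zero patterns of $(y_{i1},\dots,y_{ik_i})$ depend only on whether $\ell_i(x)=0$, and they can be chosen independently for different $i$.

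**Proposition 3.2.** *Let $M$ be the projective complement of the series extension. Suppose $\lambda^N=1$ and $\lambda^{k_i}\neq1$ for $i\le n$. Let $\mathcal N$ be the local system on $U^\circ$ with monodromy $\lambda^{k_i}$ around $\ell_i=0$, for $1\le i\le n+3$. Then*
$$H^q(M;\mathcal L_\lambda)\cong H^{q-\kappa}(U;\iota_!\mathcal N).$$

*Proof.* Since $\ell_1(x)=y_{11}\ne0$ on $M$, there is a projection $\pi:M\to\mathbb P^2$. Its fiber over $[x]$ is $\prod_i\rho_{k_i}^{-1}(\ell_i(x))$.

By Lemma 3.1(3), the fibers over $\mathbb P^2\setminus U$ have no compactly supported cohomology with coefficients in $\mathcal L_\lambda^\vee$. By base change, the same holds for the closed set $\pi^{-1}(\mathbb P^2\setminus U)$. Poincaré duality then gives
$$H^*(M;\mathcal L_\lambda)=H^*(\pi^{-1}U;\mathcal L_\lambda).$$

The coordinates $y_{ir}/\ell_i(x)$ identify $\pi^{-1}U^\circ$ with $U^\circ\times\prod_i\Delta_{k_i}$. They identify $\mathcal L_\lambda$ with the external product of $\mathcal N$ and the systems $\mathcal S$. By Lemma 3.1(1), $R\pi_*\mathcal L_\lambda$ restricts to $\mathcal N[-\kappa]$ on $U^\circ$.

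Now take a point of $Z$. By symmetry, assume it has $x_1=0$ and lies in the chart $x_3=1$. Let $D\times D'\subset U$ be a small bidisc centered at it. Dividing $y_{ir}$ by $\ell_i(x)$ for $i\le n$ gives
$$\pi^{-1}(D\times D')\cong\rho_{k_{n+1}}^{-1}(D)\times\rho_{k_{n+2}}^{-1}(D')\times\Delta_{k_{n+3}}\times\prod_{i\le n}\Delta_{k_i}.$$
The first factor is acyclic by Lemma 3.1(2). So the stalks of $R\pi_*\mathcal L_\lambda$ vanish along $Z$, and $(R\pi_*\mathcal L_\lambda)|_U=\iota_!\mathcal N[-\kappa]$. ∎

**Corollary 3.3.** *Suppose in addition that $\lambda^{k_{n+j}}=1$ for $j=1,2,3$, so that $\mathcal N$ extends to a local system $L$ on $U$. Suppose also that $H^1(U;L)=0$. Then $H^q(M;\mathcal L_\lambda)=0$ for $q\le\kappa$, and*
$$\dim H^{\kappa+1}(M;\mathcal L_\lambda)=\begin{cases}1&\text{if }L|_Z\text{ is trivial},\\0&\text{otherwise.}\end{cases}$$

*Proof.* Here $H^*(U;\iota_!\mathcal N)=H^*(U,Z;L)$, and $H^0(U;L)=H^1(U;L)=0$. The long exact sequence of the pair gives $H^0(U,Z;L)=0$ and $H^1(U,Z;L)\cong H^0(Z;L)$. ∎

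## 4. Proof of Theorem A

The arrangement $\mathcal A_\varepsilon$ is the series extension of the ten lines of $P_\varepsilon$ and the coordinate triangle, with $k_1=\dots=k_{10}=1$ and $k_{11}=k_{12}=k_{13}=2$. Thus $N=16$ and $\kappa=3$.

### The lattice

Two of the ten lines meet on $x_1=0$, $x_2=0$ or $x_3=0$ exactly when they have the same $a_i'$, $a_i$ or $a_i/a_i'$, respectively. On each side of the triangle they meet in five pairs, at five distinct points.

| side | pairs | common values |
|---|---|---|
| $x_1=0$ | {1,7}, {2,3}, {4,9}, {5,6}, {8,10} | $V_1=\{4,16,-2,8,-\varepsilon\}$ |
| $x_2=0$ | {1,10}, {2,4}, {3,6}, {5,7}, {8,9} | $V_2=\{4,16,-2,-1,8\varepsilon\}$ |
| $x_3=0$ | {1,2}, {3,5}, {6,7}, {4,8}, {9,10} | $V_3=\{1,-\frac18,-\frac14,-8,-4\varepsilon\}$ |

No three of the ten lines are concurrent. Equivalently, no three of the points $(a_i,a_i')$ are collinear. The next table lists the slopes from point $i$ to the later points. For either sign, no slope is repeated within a row.

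| $i$ | to $i+1,\dots,7$ | to $8,9,10$ for $\varepsilon=1$ | to $8,9,10$ for $\varepsilon=-1$ |
|---|---|---|---|
| 1 | 1, −2, −1/2, −4/5, −2/3, 0 | −5/4, −3/2, ∞ | 1/4, 1/2, ∞ |
| 2 | 0, ∞, 8/17, 4/9, 12/17 | 17/8, 9/4, 17/12 | 5/8, 3/4, 5/4 |
| 3 | −1, −8, ∞, −12 | −17/10, −9/5, −17/6 | 5/2, 3, −5/2 |
| 4 | −10/17, −5/9, −6/17 | −1/8, 0, −1/12 | −1/8, 0, −1/4 |
| 5 | 0, ∞ | −1, −10/9, −9/5 | 1, 10/7, −7/5 |
| 6 | −4 | −9/10, −1, −3/2 | 7/6, 5/3, −7/6 |
| 7 | | −5/9, −2/3, −1 | 3/7, 6/7, −3/5 |

The slopes from point 8 to points 9 and 10 are $\infty$ and $0$.

So for both signs the thirteen lines have the same 15 triple points, and their other 33 intersection points are double. Hence $\mathcal A_+$ and $\mathcal A_-$ have isomorphic lattices.

### The eigenvalue $-1$

Here $L$ is the sign system of $P_\varepsilon$, and $H^1(U;L)=0$ by (R1). The restriction of $P_\varepsilon$ to $x_j=0$ is $g_j^2$, where
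$$g_1=\prod_{v\in V_1}(vx_2+x_3),\qquad g_2=\prod_{v\in V_2}(vx_1+x_3),\qquad g_3=1024\,\varepsilon\prod_{v\in V_3}(vx_1+x_2).$$
The products of the elements of $V_1$, $V_2$ and $V_3$ are $1024\varepsilon$, $1024\varepsilon$ and $\varepsilon$. Therefore
$$g_1(e_3)=g_2(e_3),\qquad g_1(e_2)=g_3(e_2),\qquad g_3(e_1)=\varepsilon\,g_2(e_1).\tag{3}$$

The sections of the cover $w^2=P_\varepsilon$ over $H_j$ are $w=\pm g_j$. By (3), they can be glued to a section over $Z$ if and only if $\varepsilon=1$. Corollary 3.3 now gives, over any $\Bbbk$ of characteristic other than 2,
$$H^q(M;\mathcal L_{-1})=0\quad(q\le3),\qquad \dim H^4(M;\mathcal L_{-1})=\begin{cases}1&\varepsilon=1,\\0&\varepsilon=-1.\end{cases}\tag{4}$$

### The eigenvalues $\lambda\ne\pm1$

Let $\lambda^{16}=1$ and $\lambda^2\neq1$. Then $\mathcal N$ has nontrivial monodromy around each branch of the normal crossing divisor $Z$. So $\iota_!\mathcal N=R\iota_*\mathcal N$, and $H^q(M;\mathcal L_\lambda)=H^{q-3}(U^\circ;\mathcal N)$.

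Apply (R4) with $d=2$, weight 1 on the ten lines, and weight 2 on the three sides. Each of the ten lines meets six of the other nine in double points. A 6-regular graph on ten vertices is connected, so a solution $\eta$ is constant on the ten lines. The triple points then force $\eta=0$ on the sides. Thus $H^1(U^\circ;\mathcal N)=0$. Also $H^0(U^\circ;\mathcal N)=0$, so $H^q(M;\mathcal L_\lambda)=0$ for $q\le4$.

### The Betti numbers

The polynomial $\sum_q(-1)^qb_q(M)t^{5-q}$ counts the points of $M$ over $\mathbb F_t$ for large primes $t$. Counting separately over $U^\circ$, the three open sides and the three corners gives
$$\begin{aligned}&(t^2-12t+51)(t-2)^3+3(t-6)(t-1)(t-2)^2+3(t-1)^2(t-2)\\&\qquad=t^5-15t^4+105t^3-356t^2+567t-342.\end{aligned}$$

So $\chi(M)=-40$. Since $M$ is affine of dimension 5, we get $\dim H^5(M;\mathcal L_\lambda)=40$ for all $\lambda\ne1$, with one exception: the dimension is $41$ when $\lambda=-1$ and $\varepsilon=1$. Summing over $\lambda$ in (1) proves Theorem A. ∎

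## 5. Proof of Theorem B

### Degrees $q\geq4$

Theorem A covers $q=4$. For $q\ge5$, let $\mathcal G$ consist of an even number $n\geq q-2$ of hyperplanes in general position in $\mathbb Q^{q-3}$. By (R1), $\Pi_{-1}(\mathcal G)=\binom{n-2}{q-4}t^{q-4}$.

By Section 4, $\Pi_\lambda(\mathcal A_+)-\Pi_\lambda(\mathcal A_-)$ equals $t^4+t^5$ for $\lambda=-1$ and vanishes otherwise. By (1) and (2), the Poincaré polynomials of $F(\mathcal A_\pm\times\mathcal G)$ differ by $\binom{n-2}{q-4}t^q(1+t)^2$. So their $q$-th Betti numbers differ.

### The arrangements for $q=3$

Keep $U$, $L$, $H_j$ and $g_j$ from Section 4. For general $c_1,c_2,c_3\in\mathbb Q$ put
$$m=c_1x_2+c_2x_3,\qquad\beta_1=x_1+m,\quad\gamma_1=x_1-m,\qquad\beta_2=x_2+c_3x_3,\quad\gamma_2=x_2-c_3x_3.$$
Define $\mathcal B_\varepsilon$ in $\mathbb C^5$, with coordinates $x_1,x_2,x_3,u_1,u_2$, by the polynomial
$$P_\varepsilon R_1R_2,\qquad R_i=(u_i^2-\beta_i^2)(u_i^2-\gamma_i^2).$$
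We will show that $b_3(F(\mathcal B_-))=b_3(F(\mathcal B_+))+1$. Write $M=M(\mathcal B_\varepsilon)$.

Roots of $R_i$ collide over the four lines $\beta_i\gamma_i(\beta_i^2-\gamma_i^2)=0$. Call this set of lines $\mathcal D_i$, and let $o_i$ be their common point. Then $o_1$ is a general point of $H_1$, and $o_2=e_1$. Put $Z_i=U\cap\{\beta_i^2=\gamma_i^2\}$ and $H_m=U\cap\{m=0\}$. Thus
$$Z_1=H_1\cup H_m,\qquad Z_2=H_2\cup H_3,\qquad Z_1\cap Z_2=\{e_1,e_2,e_3\}.$$

For general parameters the following holds for both signs.

**(G)** *Among the ten lines and $\mathcal D_1\cup\mathcal D_2$, the only points on three or more lines are the 15 triple points of Section 4, the point $o_1$ (on the lines of $\mathcal D_1$), and the point $o_2$ (on the lines of $\mathcal D_2$ and on $m=0$).*

Indeed, each of $m,\beta_2,\gamma_2$ defines a general line through $e_1$, and each of $\beta_1,\gamma_1$ defines a general line of the plane. Two of these five lines meet at $o_1$, at $o_2$, or at a general point of the plane. Among any three of them, two meet at $o_1$ or at $o_2$.

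For fixed $x$, the possible sets of hyperplanes of $\mathcal B_\varepsilon$ through $(x,u_1,u_2)$ depend only on which of the eighteen linear forms in (G) vanish at $x$. So $\mathcal B_+$ and $\mathcal B_-$ have isomorphic lattices.

### The eigenvalues $\lambda\neq\pm1$

If $\lambda^{18}=1$ and $\lambda\neq\pm1$, the order of $\lambda$ is divisible by 3. Consider the hyperplanes through a point $(x,u_1,u_2)\ne0$ with $\ell_1(x)=0$.

- If $x=0$, there are 10 or 14 of them.
- If $[x]$ is one of the 15 triple points, they consist of two of the $\ell_i$, at most two factors of one $R_i$, and at most one factor of the other. They form a connected matroid only if there are exactly four.
- In all other cases they are linearly independent, by (G).

So every dense flat in $\{\ell_1=0\}$ lies on 1, 4, 10 or 14 hyperplanes. None of these numbers is divisible by 3, and (R3) gives $H^3(M;\mathcal L_\lambda)=0$.

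It remains to compute $H^3(M;\mathcal L_{-1})$, which is dual to $H_c^5(M;\mathcal L_{-1})$.

### The direct image for $\lambda=-1$

The space $M$ is the fiber product over $U$ of two families $\pi_i:M_i\to U$, where $M_i=\{R_i\ne0\}$ lies in the total space of $\mathcal O(1)|_U$. Let $S_i$ be the sign system of $R_i$, and put $K_i=R\pi_{i!}S_i[1]$. The Künneth and projection formulas give
$$H^5_c(M;\mathcal L_{-1})=H^3_c(U;L\otimes K_1\otimes K_2).\tag{5}$$

Push $S_i$ forward along $u_i\mapsto s=u_i^2$. It splits into the sign system of $(s-\beta_i^2)(s-\gamma_i^2)$ and that of $s(s-\beta_i^2)(s-\gamma_i^2)$, the latter extended by zero across $s=0$. Write $K_i=K_i^+\oplus E_i$ for the resulting splitting.

*The summand $K_i^+$.* Let $V$ be the total space of $\mathcal O(2)|_U$, and let $\nu:V^\times\hookrightarrow V$ be the complement of the zero section. Consider the sum map $V^\times\times_UV^\times\to V$, $(y,y')\mapsto y+y'$, with the sign system of $y/y'$. By parts 1 and 2 of Lemma 3.1, its direct image is $\nu_!\mathbb C[-1]$. By Verdier duality, its direct image with compact supports is $R\nu_*\mathbb C[-1]$.

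The complex $R\nu_*\mathbb C$ is the cone of the Thom class of the zero section. Set $y=s-\gamma_i^2$ and $y'=\beta_i^2-s$, and apply base change along the section $\beta_i^2-\gamma_i^2$ of $V$. This gives
$$K_i^+=\operatorname{Cone}\big(\mathbb C_{Z_i}[-2]\longrightarrow\mathbb C_U\big),\tag{6}$$
where the arrow is the class of the divisor $Z_i$ in $H^2_{Z_i}(U)$.

*The summand $E_i$.* On every fiber, the second sign system has monodromy $-1$ at $s=\infty$. So $E_i$ is a sheaf, placed in degree 0. Off $\mathcal D_i$, rescaling $s$ by $\gamma_i^2$ shows that $E_i=\phi_i^*\mathcal E$. Here $\phi_i=\beta_i/\gamma_i$, and $\mathcal E$ is the local system on $\mathbb P^1\setminus\{0,\pm1,\infty\}$ given by $H^1$ of the elliptic curves
$$w^2=s(s-1)(s-\tau^2).$$
This is the pullback of the Legendre family by $\tau\mapsto\tau^2$. Hence $\mathcal E$ is irreducible of rank two, and its local monodromy at $\tau=0$ has infinite order.

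**Lemma 5.1.** *If $\{i,j\}=\{1,2\}$, then $H^3_c(U;L\otimes E_i\otimes K_j)=0$.*

*Proof.* The cohomology sheaves of $K_j$ are $\mathbb C\oplus E_j$ in degree 0 and $\mathbb C_{Z_j}$ in degree 1. Put $\mathcal W=L\otimes(\mathbb C\oplus E_j)$. It suffices to prove
$$H_c^2(Z_j;L\otimes E_i)=0\qquad\text{and}\qquad H^3_c(U;E_i\otimes\mathcal W)=0.$$

The first group is the sum, over the components of $Z_j$, of the monodromy coinvariants on a dense open subset. Each component other than $H_m$ is a side of the triangle that misses $o_i$. There $L$ is trivial and $E_i$ is irreducible of rank two. On $H_m\setminus\{o_2\}$, the system $E_2$ is constant and $L$ is nontrivial. So all these coinvariants vanish.

For the second group, we may replace $U$ by any dense Zariski open subset $U'$. This is because $U\setminus U'$ has dimension at most one, so $H^3_c(U')\to H^3_c(U)$ is onto.

The sheaf $\mathcal W$ is a local system off fourteen lines, namely the ten lines and $\mathcal D_j$. Let $C\subset\mathbb P^1$ parametrize the lines through $o_i$ that contain no intersection point of these fourteen lines. By (G), the line $\beta_i=0$ is one of them, so $0\in C$.

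Remove $o_i$ and the fourteen lines from $\mathbb P^2$. Over $C$, the map $\phi_i$ is then a fiber bundle with punctured lines as fibers. On each fiber, a loop around $\ell_1=0$ acts on $\mathcal W$ by $-1$. So $R\phi_{i!}\mathcal W=\mathcal R[-1]$ for a local system $\mathcal R$ on $C$.

Let $U'$ be the part of this bundle over $C^\circ=C\setminus\{0,\pm1,\infty\}$. Then
$$H^3_c(U';E_i\otimes\mathcal W)=H^2_c(C^\circ;\mathcal E\otimes\mathcal R)=\operatorname{Hom}(\mathcal E,\mathcal R^\vee)^\vee.$$
A nonzero map $\mathcal E\to\mathcal R^\vee$ would be injective, since $\mathcal E$ is irreducible. That is impossible, because the local monodromy at $0$ is trivial for $\mathcal R^\vee$ and nontrivial for $\mathcal E$. ∎

### Conclusion

By (5) and Lemma 5.1,
$$H^5_c(M;\mathcal L_{-1})=H^3_c(U;L\otimes K_1^+\otimes K_2^+).$$
By (6), this tensor product has a filtration with graded pieces
$$L,\qquad (L|_{Z_1}\oplus L|_{Z_2})[-1],\qquad L|_{Z_1\cap Z_2}[-2].$$
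By (R1) and duality, $H^3_c(U;L)=H^4_c(U;L)=0$. So the group we want is the cokernel of the connecting map
$$H^0(Z_1\cap Z_2;L)\longrightarrow H^2_c(Z_1;L)\oplus H^2_c(Z_2;L).$$

Up to an overall sign on each summand, which does not affect the rank, the two components are given by the class of $Z_2$ restricted to $Z_1$ and the class of $Z_1$ restricted to $Z_2$. Thus an element of the stalk $L_x$ maps to its class on each component of $Z_i$ through $x$, multiplied by the intersection number at $x$ of that component with the other divisor.

We have $H^2_c(H_m;L)=0$. So the target has a basis $[g_1],[g_2],[g_3]$, given by the trivializations $g_j$ of $L|_{H_j}$. All the relevant intersection numbers are 1. By (3), the images of the stalks at $e_3$, $e_2$ and $e_1$ are spanned by
$$[g_1]+[g_2],\qquad[g_1]+[g_3],\qquad[g_2]+\varepsilon[g_3].$$
These vectors have rank 3 if $\varepsilon=1$ and rank 2 if $\varepsilon=-1$. Hence $H^3(M;\mathcal L_{-1})$ is zero for $\mathcal B_+$ and one-dimensional for $\mathcal B_-$. With (1), this proves Theorem B. ∎

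## 6. Proof of Theorem C

By (1), Theorem C follows from the next proposition.

**Proposition 6.1.** *For each $d\geq2$ there are lattice-isomorphic arrangements $\mathcal A^d_\pm$, whose cardinality is divisible by $d$, and an integer $\kappa$ with the following property. For every $\Bbbk$ and every $\lambda\in\Bbbk^*$ of order $d$,*
$$\Pi_\lambda(\mathcal A^d_+)\equiv t^{\kappa+1},\qquad\Pi_\lambda(\mathcal A^d_-)\equiv0\pmod{t^{\kappa+2}}.$$

*Proof.* For $d=2$ this is (4). For $d\geq3$ we combine a configuration either with a copy of itself or with its complex conjugate, following the idea of [Ry] and [G].

Let $\zeta\in\mathbb C$ be a primitive $d$-th root of unity. For general $c_1,c_2\in\mathbb C^*$ put
$$h_\zeta=\frac{(x_1+x_2)^d-x_3^d}{(\zeta x_1+x_2)^d-x_3^d},\qquad f_\pm=h_\zeta(x_1,x_2,x_3)\,h_{\zeta^{\mp1}}(c_1x_1,c_2x_2,x_3).$$

The divisor of $f_\pm$ consists of two groups of $2d$ lines, one for each factor, and all their coefficients are nonzero. A general diagonal translate of such a line misses any given point. So lines from different groups meet only in double points, off the coordinate triangle. The lines of $h_\zeta$ and $h_{\zeta^{-1}}$ are complex conjugate. Hence the lattice of the $4d$ lines together with the triangle does not depend on the sign.

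Let $\mathcal A_\pm^d$ be the series extension with $k_i=1$ on the zeros of $f_\pm$, $k_i=d-1$ on its poles, and $k_i=d$ on the three sides. It has $2d^2+3d$ hyperplanes. The system $L$ of Corollary 3.3 is associated with the cover $w^d=f_\pm$ and a faithful character of its deck group.

By (R2), $\pi_1(U\setminus H_3)$ is a product of two groups, and $L$ is nontrivial on both. The Künneth formula gives $H^1(U\setminus H_3;L)=0$. Since $\pi_1(U\setminus H_3)\to\pi_1(U)$ is onto, $H^1(U;L)=0$ as well.

On $H_1\cup H_2$ we have $f_\pm=1$. On $H_3$ we have $f_\pm=g^d$, where
$$g=\frac{x_1+x_2}{\zeta x_1+x_2}\cdot\frac{c_1x_1+c_2x_2}{\zeta^{\mp1}c_1x_1+c_2x_2}.$$
Here $g(e_2)=1$. The value $g(e_1)$ is $1$ for $f_+$ and $\zeta^{-2}\neq1$ for $f_-$. So $L|_Z$ is trivial for $f_+$ and nontrivial for $f_-$. Apply Corollary 3.3. ∎

## 7. Proof of Theorem D

Fix a prime $d\ne p$. We multiply the pair of Proposition 6.1 by a fixed arrangement that produces $p$-torsion. For this we use the deleted monomial arrangement of [CDS] and the polarization of [DS], and we prove the properties we need.

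Let $T\subset\mathbb P^2$ be the complement of the $n=3p+2$ lines
$$xy(x^p-y^p)(x^p-z^p)(y^p-z^p)=0.$$
Put
$$f=\frac{x^p(y^p-z^p)}{y^p(x^p-z^p)},\qquad\text{so that}\qquad1-f=\frac{z^p(x^p-y^p)}{y^p(x^p-z^p)}.$$
Let $w_H$ be the order of $f$ along the line $H$. For $\lambda\in\Bbbk^*$ of order $d$, let $L_\lambda$ be the local system on $T$ with monodromies $\lambda^{w_H}$.

**Lemma 7.1.** *The group $H^1(T;L_\lambda)$ is zero for $\Bbbk=\mathbb C$ and nonzero for $\Bbbk=\overline{\mathbb F}_p$.*

*Proof.* Over $\mathbb C$ we apply (R4). Let $\eta$ be a solution, and let $\xi$ range over the $p$-th roots of unity. The double points on $x=0$ show that $\eta$ has a constant value $s$ on the lines $y=\xi z$, and the value $ps$ on $x=0$. Likewise it has a constant value $s'$ on the lines $x=\xi z$, and the value $ps'$ on $y=0$. The point $(0:1:0)$ gives $p(s+s')=0$, so $s'=-s$. The triple points $(\xi:1:1)$ then give $\eta=0$ on the lines $x=\xi y$. Thus $\eta=sw$.

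For the second claim, let $\widetilde T$ be the cover $v^d=f$. The $d$ functions $1-\omega v$, with $\omega^d=1$, have disjoint zero sets, and their product is $1-f$. So their divisors on $\widetilde T$ are divisible by $p$, and their $p$-th roots define classes in $H^1(\widetilde T;\mathbb F_p)$.

Near a general point of the line $x=y$, the cover has $d$ sheets. On each sheet exactly one of these functions vanishes along the line, and it does so to order one. Evaluating on the corresponding meridians shows that the $d$ classes are independent. They span a regular representation of the deck group, so every character occurs in $H^1(\widetilde T;\overline{\mathbb F}_p)$. ∎

For each of the $n$ lines $H$, let $\ell_H$ be a defining form. Choose an integer $k_H\geq3$ with $k_H\equiv w_H\pmod d$, and introduce a new variable $u_H$. Let $\mathcal T$ be the arrangement in $\mathbb C^{3+n}$ defined by
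$$\prod_H\ \ell_H\prod_{r=1}^{k_H-1}(u_H-r\ell_H).$$

The coordinates $u_H/\ell_H$ identify $M(\mathcal T)$ with $T\times\prod_H(\mathbb C\setminus\{1,\dots,k_H-1\})$. For $\lambda$ of order $d$, the Künneth formula gives
$$\Pi_\lambda(\mathcal T)=\Big(\prod_H(k_H-2)\Big)\,t^n\sum_i\dim H^i(T;L_\lambda)\,t^i.\tag{7}$$
By Lemma 7.1, this polynomial is divisible by $t^{n+2}$ over $\mathbb C$, while over $\overline{\mathbb F}_p$ its lowest term has degree $n+1$.

The cardinality $|\mathcal T|=\sum k_H$ can be any sufficiently large multiple of $d$. Choose it so that $|\mathcal A^d_\pm|+|\mathcal T|=dp'$, where $p'$ is a prime larger than both $p$ and $|\mathcal A_\pm^d|$. Put
$$F_\pm=F(\mathcal A^d_\pm\times\mathcal T),\qquad q=\kappa+n+2.$$

Since $p\nmid dp'$, formula (1) applies over both fields. By (2), only eigenvalues with $\lambda^d=1$ contribute, and the contribution of $\lambda=1$ does not depend on the field. Set
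$$\delta_i^\pm=\dim H^i(F_\pm;\overline{\mathbb F}_p)-\dim H^i(F_\pm;\mathbb C).$$
Proposition 6.1, together with (2) and (7), gives
$$\delta_q^-=0,\qquad\delta_{q-1}^+=0,\qquad\delta_q^+>0.$$

By the universal coefficient theorem, $\delta^\pm_i=\tau^\pm_i+\tau^\pm_{i-1}$, where $\tau_i^\pm$ is the number of cyclic summands of the $p$-primary torsion of $H_i(F_\pm;\mathbb Z)$. Hence $\tau_q^-=0$, $\tau_{q-1}^+=0$ and $\tau_q^+>0$. This proves Theorem D. ∎
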